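\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ddc}{\mathrm{dd}^{\mathrm c}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}

\title{Valuative classification of singularity types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all singularity types of positive mass in a big class on a compact K\"ahler manifold, up to $P$-equivalence. They are in bijection with finite measures of generalized valuations, and the $\cI$-good ones correspond to the valuations that factor through multiplier ideals.
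\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n\geq1$. Two quasi-plurisubharmonic (quasi-psh) functions $\varphi,\psi$ on $X$ are \emph{$\cI$-equivalent} if $\cI(k\varphi)=\cI(k\psi)$ for all $k>0$. This relation behaves as in algebraic geometry. It is detected by divisorial valuations \cite{BFJ08}, and by Xia's analytic Bertini theorem \cite{Xia22,Xia26a} it survives restriction to quasi-every member of a base-point free linear system.

Monge--Amp\`ere equations see more. The relevant relation there is \emph{$P$-equivalence} \cite{DDL18}: potentials $\varphi,\psi$ of positive non-pluripolar mass are $P$-equivalent if $\varphi$, $\psi$ and $\max(\varphi,\psi)$ have the same mass. Each $\cI$-class contains one distinguished $P$-class, whose members are called \emph{$\cI$-good}, and in general many others, which no multiplier ideal can tell apart. What are all the $P$-classes? The classification of singularities is the central question of Xia's book \cite[Preface]{Xia26b}. The $\cI$-good classes are described there, following Darvas--Xia \cite{DX22}, as limits of analytic singularities. Much less is known about the others. Li--Xia \cite{LX26} showed that they occur even among isolated singularities with zero Lelong number. For germs in the local Cegrell class, Hiep \cite{Hiep26} recently obtained an orthogonal decomposition and a duality theory for residual masses at a point.

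We treat arbitrary singularities, with no assumption on the polar locus. Let $\cD$ be the vector space of differences of quasi-psh functions on $X$, defined outside pluripolar sets. It is stable under $\max$ and $\min$. We write $L^0(\Omega,m)$ for the space of real measurable functions modulo equality almost everywhere.

\begin{definition}
A \emph{measured valuation} on $X$ is a finite measure space $(\Omega,m)$ together with a linear map $\nu\colon\cD\to L^0(\Omega,m)$ such that
\[
\nu(\max(f,g))=\max(\nu(f),\nu(g))\,,\qquad \nu(1)=0\,,
\]
and such that $\nu(f)>0$ a.e.\ for at least one $f$. We allow $m=0$. Two measured valuations are \emph{equivalent} if
\[
m\{\nu(f)>0\}=m'\{\nu'(f)>0\}\qquad\text{for all }f\in\cD\,.
\]
A measured valuation is \emph{algebraic} if $\nu(\varphi)=\nu(\psi)$ whenever $\varphi$ and $\psi$ are $\cI$-equivalent.
\end{definition}

Thus $-\nu(\varphi)$ is a random Lelong number of $\varphi$. Multiplying $\nu$ by a positive function on $\Omega$ does not change its class, so a class may be thought of as a finite measure on a projectivized space of valuations.

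Let $\theta$ be a smooth closed real $(1,1)$-form representing a big class. Write $\theta_\varphi=\theta+\ddc\varphi$, and let $V_\theta$ be the largest non-positive $\theta$-psh function. All products of currents in this paper are non-pluripolar products.

\begin{theorem}\label{thm:main}
Let $\varphi\leq0$ be $\theta$-psh with $\int_X\theta_\varphi^n>0$, and put $e=V_\theta-\varphi$. There is a measured valuation, unique up to equivalence, such that $\nu(e)>0$ a.e.\ and
\begin{equation}\label{eq:main}
\int_\Omega\frac{\nu(f)}{\nu(e)}\dd m
= n\,\frac{\int_X\ddc f\wedge\theta_\varphi^{n-1}}{\int_X\theta_\varphi^n}
\qquad\text{for all }f\in\cD\text{ with }f=O(e+1)\,.
\end{equation}
This defines a bijection
\[
\left\{\begin{array}{c}\theta\text{-psh functions of positive mass}\\ \text{up to $P$-equivalence}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{measured valuations on }X\\ \text{up to equivalence}\end{array}\right\}.
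\]
The function $\varphi$ is $\cI$-good if and only if its measured valuation is algebraic.
\end{theorem}

The right-hand side does not involve $\theta$, and no condition of energy, integrability or total mass is imposed on it. On a curve, the theorem reduces to the classification of currents by their polar parts (Example~\ref{ex:curve}). In every dimension, $\nu(f)/\nu(e)$ is the limit in law of $f/t$ under a natural measure on the level set $\{e=t\}$ (Proposition~\ref{prop:law}).

Two consequences are a valuative criterion for the $P$-partial order, in particular for full Monge--Amp\`ere mass (Corollary~\ref{cor:val}), and a Calabi--Yau theorem for all potentials of positive mass (Corollary~\ref{cor:CY}). We also show that new valuations appear even when $\Omega$ is a point: on every compact K\"ahler surface there is a real-valued one which is nonzero on a function without Lelong numbers (Proposition~\ref{prop:exotic}). We do not treat potentials of mass zero, and we do not give an explicit list of all measured valuations when $n\geq2$.

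Equation \eqref{eq:main} is an analogue of the logarithmic Minkowski problem \cite{BLYZ13}, and is closest to Schneider's version for coconvex sets \cite{Sch18}. Related variational problems in the algebraic setting were solved by Boucksom--Favre--Jonsson \cite{BFJ15} and Lehmann--Xiao \cite{LX16}. Real-valued functionals on psh germs that respect maxima were studied by Rashkovskii \cite{Ras06}. Our proof rests on the relative pluripotential theory of Darvas--Di Nezza--Lu. It also uses a truncation idea of Witt Nystr\"om \cite{WN19b} and the notion of num\'eraire from mathematical finance \cite{Kar10}.

\section{Measured valuations}

We write $M(\varphi)=\int_X\theta_\varphi^n$ and $|m|=m(\Omega)$. Inequalities in $\cD$ are understood quasi-everywhere (q.e.), that is, outside a pluripolar set. For a function $h$, let $P_\theta(h)$ be the largest $\theta$-psh function lying below $h$ q.e. For $\varphi\in\PSH(X,\theta)$, put
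\[
P_\theta[\varphi]=\bigl(\sup\{\psi\in\PSH(X,\theta):\psi\leq0,\ \psi\leq\varphi+O(1)\}\bigr)^*\,.
\]
A \emph{model potential} is a function $\Phi=P_\theta[\Phi]$ with $M(\Phi)>0$. We recall the results that we need.

\begin{enumerate}
\item[(P1)] Non-pluripolar products are symmetric, multilinear and local in the plurifine topology, and they put no mass on pluripolar sets \cite{BEGZ10}.
\item[(P2)] The total mass of a mixed product does not decrease when a potential is replaced by a less singular one. The mass $M$ is continuous along sequences increasing a.e. See \cite{WN19a} and \cite[Theorems~1.1 and~2.3]{DDL18}.
\item[(P3)] The function $M^{1/n}$ is concave, and $\int_X\theta_\psi\wedge\theta_\varphi^{n-1}\geq M(\psi)^{1/n}M(\varphi)^{1-1/n}$ \cite{DDL21a}.
\item[(P4)] If $M(\varphi)>0$, then $P_\theta[\varphi]$ is the unique model potential that is $P$-equivalent to $\varphi$ \cite{DDL18}. The mass is continuous along decreasing sequences of model potentials whose masses are bounded away from $0$ \cite[Proposition~4.8]{DDL21b}.
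\item[(P5)] If $\varphi\leq\psi$ are $\theta$-psh, $b>1$ and $b^nM(\varphi)>(b^n-1)M(\psi)$, then some $\theta$-psh function lies below $b\varphi-(b-1)\psi$ \cite[Lemma~4.3]{DDL21b}.
\item[(P6)] If $h$ is quasi-continuous and $P_\theta(h)\in\PSH(X,\theta)$, then $\theta_{P_\theta(h)}^n$ is carried by $\{P_\theta(h)=h\}$. If $\varphi\leq\psi$ are $\theta$-psh, then $\theta_\varphi^n\leq\theta_\psi^n$ on $\{\varphi=\psi\}$. See \cite[Section~2]{DDL23}.
\end{enumerate}

Fix $\varphi\in\PSH(X,\theta)$ with $M(\varphi)>0$. Any $f\in\cD$ can be written $f=v-u$, where $u,v$ are $\omega$-psh for some K\"ahler form $\omega$. We set
\[
\ddc f\wedge\theta_\varphi^{n-1}:=\omega_v\wedge\theta_\varphi^{n-1}-\omega_u\wedge\theta_\varphi^{n-1}\,,\qquad
\sigma_\varphi(f):=\frac{n}{M(\varphi)}\int_X\ddc f\wedge\theta_\varphi^{n-1}\,.
\]
By (P1), these do not depend on the choices and are linear in $f$. By (P2), $\sigma_\varphi(f)\geq0$ whenever $f$ is bounded below. Likewise, $\nu(f)\geq0$ for such $f$ and any measured valuation.

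\begin{example}
Let $E_1,E_2,\dots$ be prime divisors over $X$ and let $m_i>0$ be summable weights. Take $\Omega=\{1,2,\dots\}$, and for quasi-psh $u$ let $-\nu(u)(i)$ be the generic Lelong number of $u$ along $E_i$. This is an algebraic measured valuation.
\end{example}

\begin{example}\label{ex:curve}
Let $n=1$, and let $m$ be a finite measure on $\Omega=X$ carried by a polar set. Let $\nu(f)$ be the Radon--Nikodym derivative of the distribution $-\ddc f$, a signed measure, with respect to $m$. By \cite{BP04}, the polar part of $-\ddc\max(f,0)$ is the positive part of the polar part of $-\ddc f$. Hence $\nu$ is a measured valuation. If $\theta$ is K\"ahler, then \eqref{eq:main} holds when $m$ is the polar part of $\theta_\varphi$ divided by $M(\varphi)$. By Theorem~\ref{thm:main}, every measured valuation on a curve is equivalent to one of these.
\end{example}

No continuity is required in the definition of a measured valuation. It turns out to be automatic.

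\begin{lemma}\label{lma:cont}
\leavevmode
\begin{enumerate}
\item Let $\psi_j\leq\psi_j'$ be $\theta$-psh functions of positive mass with $M(\psi_j)/M(\psi_j')\to1$. After passing to a subsequence, there are $\eta\in\PSH(X,\theta)$ and constants $C_j$ such that
\[
0\leq\psi_j'-\psi_j\leq C_j-2^{-j}\eta\,.
\]
In particular, $\nu(\psi_j')-\nu(\psi_j)\to0$ a.e.\ along this subsequence, for any measured valuation.
\item If $\varphi$ and $\psi$ are $P$-equivalent, then $\nu(\varphi)=\nu(\psi)$.
\item If $\psi_j\in\PSH(X,\theta)$ increases a.e.\ to $\psi\in\PSH(X,\theta)$, then $\nu(\psi)=\sup_j\nu(\psi_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a subsequence, (P5) applies with $b=4^j$. It gives $\eta_j\in\PSH(X,\theta)$, normalized by $\sup_X\eta_j=0$, such that $4^j(\psi_j'-\psi_j)\leq C_j'-\eta_j$. The $\eta_j$ are bounded in $L^1$, so $\eta=\sum_{j\geq1}2^{-j}\eta_j$ is $\theta$-psh. Since $-\eta_j\leq-2^j\eta$, we get (1).

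For (2), apply (1) to the constant sequences $\varphi\leq\max(\varphi,\psi)$ and $\psi\leq\max(\varphi,\psi)$. For (3), add a K\"ahler form to $\theta$ to make the masses positive, and use (P2) and (1).
\end{proof}

The next lemma bounds the mass that is lost when a potential is lowered by an element of $\cD$. It is sharp to first order, which is what the variational argument needs.

\begin{lemma}\label{lma:key}
Let $\varphi\in\PSH(X,\theta)$, let $\omega$ be a K\"ahler form, and let $u\leq v$ be $\omega$-psh. Put $f=v-u$ and
\[
\delta=\int_X(\theta_\varphi+\omega_v)^n-\int_X(\theta_\varphi+\omega_u)^n\,.
\]
If $\delta<M(\varphi)$, there is $\chi\in\PSH(X,\theta)$ with $\chi\leq\varphi-f$ and $M(\chi)\geq M(\varphi)-\delta$.
\end{lemma}

\begin{proof}
As in \cite{WN19b}, we truncate the obstacle and count the mass lying deep in its poles. For $t>0$, put $u_t=\max(u,v-t)$, so that $\min(f,t)=v-u_t$, and define
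\[
\chi_t=P_\theta\bigl(\varphi-\min(f,t)\bigr)\,,\qquad
\tau_t=(\theta_\varphi+\omega_{u_t})^n\,,\qquad
\tau=(\theta_\varphi+\omega_u)^n\,.
\]
The functions $\chi_t$ decrease with $t$, and $\varphi-t\leq\chi_t\leq\varphi$. Hence $M(\chi_t)=M(\varphi)$ by (P2).

We have $\chi_t+v\leq\varphi+u_t$, with equality $\theta_{\chi_t}^n$-a.e.\ by (P6). Also $\theta_{\chi_t}^n\leq(\theta_{\chi_t}+\omega_v)^n$ by (P1). The second half of (P6), applied to $\theta+\omega$, therefore gives $\theta_{\chi_t}^n\leq\tau_t$.

On the plurifine open set $\{u>v-t\}$, which agrees q.e.\ with $\{f<t\}$, we have $\tau_t=\tau$. Since $u_t-v$ is bounded, $\tau_t(X)=\tau(X)+\delta$. So for every Borel function $0\leq g\leq1$,
\begin{equation}\label{eq:deep}
\int_Xg\,\theta_{\chi_t}^n\leq\int_Xg\dd\tau+\delta+\tau\{f\geq t\}\,.
\end{equation}
The last term tends to $0$ as $t\to\infty$, because $\tau$ is non-pluripolar.

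The measure $\theta_{\chi_t}^n$ is carried by $A_t=\{\varphi-f\leq\sup_X\chi_t\}$. If $\sup_X\chi_t\to-\infty$, then $\tau(A_t)\to0$, and \eqref{eq:deep} gives $M(\varphi)\leq\delta$, contrary to our assumption. So $\chi=\lim_t\chi_t$ is $\theta$-psh, and $\chi\leq\varphi-f$.

Let $g_k=\min(1,\max(\chi+k,0))$. This bounded quasi-continuous function vanishes outside the plurifine open set $\{\chi>-k\}$, on which the $\chi_t$ are uniformly bounded. Plurifine locality and the Bedford--Taylor convergence theorem give
\[
\int_Xg_k\,\theta_{\chi_t}^n\longrightarrow\int_Xg_k\,\theta_\chi^n\leq M(\chi)\qquad(t\to\infty)\,.
\]
Adding \eqref{eq:deep} for $g=1-g_k$, we find $M(\varphi)\leq M(\chi)+\int_X(1-g_k)\dd\tau+\delta$. Let $k\to\infty$.
\end{proof}

Finally, we need the existence of num\'eraires. This is known, see \cite{Kar10}. We include a short proof.

\begin{lemma}\label{lma:num}
Let $\mu$ be a finite measure. Let $\cC$ be a convex set of non-negative functions in $L^0(\mu)$ that is bounded in measure, is closed under a.e.\ convergence, and contains an a.e.\ positive function. Then there is an a.e.\ positive $\hat g\in\cC$ such that $\int g/\hat g\dd\mu\leq|\mu|$ for all $g\in\cC$.
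\end{lemma}

\begin{proof}
By \cite[Lemma~A1.1]{DS94}, for any sequence $g_k$ in $\cC$ there are finite convex combinations of $g_k,g_{k+1},\dots$ that converge a.e.\ to a finite function as $k\to\infty$. The limit lies in $\cC$.

Let $U_k(x)=\int_0^x(s+1/k)^{-1}(1+s/k)^{-1}\dd s$. This function is bounded and concave, so by the preceding fact $\int U_k(g)\dd\mu$ attains its maximum over $\cC$ at some $g_k$. Differentiating along the segment from $g_k$ to $g\in\cC$, using monotone convergence, we get
\[
\int g\,U_k'(g_k)\dd\mu\leq\int g_k\,U_k'(g_k)\dd\mu\leq|\mu|\,.
\]
The functions $U_k'$ are convex and increase with $k$. Hence $\int g\,U_k'(h)\dd\mu\leq|\mu|$ for every convex combination $h$ of $g_k,g_{k+1},\dots$. Let $\hat g\in\cC$ be a limit of such combinations. Fatou's lemma gives $\int g\,U_k'(\hat g)\dd\mu\leq|\mu|$ for all $k$. Since $U_k'(x)$ increases to $1/x$, both assertions follow.
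\end{proof}

\section{The classification theorem}

We prove Theorem~\ref{thm:main} relative to an arbitrary model potential $\Phi$. The statement in the introduction is the case $\Phi=V_\theta$. Put
\[
\cP=\{\psi\in\PSH(X,\theta):\psi\leq\Phi\}\,,\qquad e_\psi=\Phi-\psi\,,
\]
and let $\cP_{>0}\subseteq\cP$ consist of the functions of positive mass. Since $\Phi$ is model, $\psi\in\cP$ implies $\psi-\sup_X\psi\in\cP$ and $P_\theta[\psi]\in\cP$.

\begin{definition}
A measured valuation $(\Omega,m,\nu)$ is \emph{associated} with $\varphi\in\cP_{>0}$ if $\nu(e_\varphi)>0$ a.e.\ and
\begin{equation}\label{eq:assoc}
\int_\Omega\frac{\nu(f)}{\nu(e_\varphi)}\dd m=\sigma_\varphi(f)
\qquad\text{for all }f\in\cD\text{ with }f=O(e_\varphi+1)\,.
\end{equation}
\end{definition}

Let $P_\theta[\varphi]_\cI$ be the largest non-positive $\theta$-psh function that is $\cI$-equivalent to $\varphi$. A potential $\varphi$ of positive mass is \emph{$\cI$-good} if it is $P$-equivalent to $P_\theta[\varphi]_\cI$. For example, $V_\theta$ is $\cI$-good. We use the following facts from \cite[Chapters~6 and~7]{Xia26b}, see also \cite{DX22}.

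\begin{enumerate}
\item[(P7)] $P$-equivalence and $\cI$-goodness do not depend on $\theta$, as long as the masses are positive. So they make sense for all quasi-psh functions. Sums, positive multiples and finite maxima preserve both $\cI$-equivalence and $\cI$-goodness. Functions with analytic singularities are $\cI$-good. If $u$ is $\cI$-good and $\omega_u$ is a K\"ahler current, there are $\omega$-psh functions $u_j\geq u$ with analytic singularities such that $\int_X\omega_{u_j}^n\to\int_X\omega_u^n$.
\end{enumerate}

\begin{theorem}\label{thm:class}
Let $\Phi$ be a model potential.
\begin{enumerate}
\item The measured valuations associated with a given $\varphi\in\cP_{>0}$ form exactly one equivalence class.
\item The functions in $\cP_{>0}$ with which a given measured valuation is associated form exactly one $P$-equivalence class in $\cP_{>0}$.
\item If $\Phi$ is $\cI$-good, then $\varphi\in\cP_{>0}$ is $\cI$-good if and only if its associated measured valuations are algebraic.
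\end{enumerate}
\end{theorem}

Here is the plan. The measured valuation of $\varphi$ comes from Kakutani's representation of the positive functional $\sigma_\varphi$. Conversely, given $(\Omega,m,\nu)$, we would like to maximize the concave functional
\[
\psi\longmapsto\log M(\psi)+\int_\Omega\log\nu(e_\psi)\dd m\,.
\]
The integral need not exist, so we use instead the variational inequality that a maximizer would satisfy. Lemma~\ref{lma:key} shows that this inequality is equivalent to \eqref{eq:assoc}, and Lemma~\ref{lma:num} solves it.

\begin{proof}
\textbf{Step 1.} We prove (1).

The seminorm $\sigma_\varphi(|f|)$ on the vector lattice $\cD$ is increasing in $|f|$ and additive on non-negative elements. The separated completion is therefore a Banach lattice whose norm is additive on the positive cone. By Kakutani's theorem \cite{Kak41}, it is isomorphic as a Banach lattice to some $L^1(\Omega',\lambda)$. We obtain a linear map $\nu\colon\cD\to L^1(\Omega',\lambda)$ that commutes with $\max$ and satisfies $\int\nu(f)\dd\lambda=\sigma_\varphi(f)$. As $\sigma_\varphi(1)=0$, we have $\nu(1)=0$.

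Take $\Omega=\{\nu(e_\varphi)>0\}$ and $m=\nu(e_\varphi)\lambda$, which is a finite measure. If $f=O(e_\varphi+1)$, then $\nu(f)$ vanishes outside $\Omega$, so \eqref{eq:assoc} holds.

For any measured valuation associated with $\varphi$, monotone convergence gives
\[
m\{\nu(f)>0\}=\lim_{k\to\infty}\sigma_\varphi\bigl(\min(k\max(f,0),e_\varphi)\bigr)\,.
\]
So any two of them are equivalent. Conversely, an equivalence class determines the number $|m|=\sup_fm\{\nu(f)>0\}$, hence whether $\nu(e_\varphi)>0$ a.e. It then determines the law of each $\nu(f)/\nu(e_\varphi)$, through the numbers $m\{\nu(f-ce_\varphi)>0\}$ with $c\in\R$. So being associated with $\varphi$ depends only on the class.

\medskip
\textbf{Step 2.} We show that $(\Omega,m,\nu)$ is associated with $\varphi\in\cP_{>0}$ if and only if $\nu(e_\varphi)>0$ a.e.\ and
\begin{equation}\label{eq:VI}
n\left(\frac{M(\psi)}{M(\varphi)}\right)^{1/n}+\int_\Omega\frac{\nu(e_\psi)}{\nu(e_\varphi)}\dd m\leq n+|m|
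\qquad\text{for all }\psi\in\cP\,.
\end{equation}
Assume that $\nu(e_\varphi)>0$ a.e. For $f\geq0$ in $\cD$, put $\Lambda(f)=\int_\Omega\nu(f)/\nu(e_\varphi)\dd m\in[0,\infty]$.

\textbf{Step 2.1.} Suppose that \eqref{eq:assoc} holds. Then $\sigma_\varphi(e_\varphi)=|m|$, and
\[
\Lambda(e_\psi)=\lim_{k\to\infty}\sigma_\varphi\bigl(\min(e_\psi,ke_\varphi)\bigr)\leq\sigma_\varphi(e_\psi)\,.
\]
Using (P3), we obtain
\[
|m|-\Lambda(e_\psi)\geq\sigma_\varphi(\psi-\varphi)
=\frac{n\int_X\theta_\psi\wedge\theta_\varphi^{n-1}}{M(\varphi)}-n
\geq n\left(\frac{M(\psi)}{M(\varphi)}\right)^{1/n}-n\,.
\]
This is \eqref{eq:VI}.

\textbf{Step 2.2.} Suppose that \eqref{eq:VI} holds. Let $f=v-u\geq0$ with $u,v\in\PSH(X,\omega)$. We apply Lemma~\ref{lma:key} to $\varepsilon u$, $\varepsilon v$ and $\varepsilon\omega$. By multilinearity, $\delta=\varepsilon M(\varphi)\sigma_\varphi(f)+O(\varepsilon^2)$. So for small $\varepsilon>0$ there is $\chi_\varepsilon\in\cP$ with
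\[
e_{\chi_\varepsilon}\geq e_\varphi+\varepsilon f\,,\qquad
\frac{M(\chi_\varepsilon)}{M(\varphi)}\geq1-\varepsilon\sigma_\varphi(f)-O(\varepsilon^2)\,.
\]
Taking $\psi=\chi_\varepsilon$ in \eqref{eq:VI} and letting $\varepsilon\to0$ gives $\Lambda(f)\leq\sigma_\varphi(f)$. In particular, $\Lambda$ is finite and extends linearly to $\cD$, and $\sigma_\varphi-\Lambda$ is a positive functional.

Next take $\psi=(1-\varepsilon)\varphi+\varepsilon\Phi$. Then
\[
e_\psi=(1-\varepsilon)e_\varphi\,,\qquad
\frac{M(\psi)}{M(\varphi)}=1+\varepsilon\sigma_\varphi(e_\varphi)+O(\varepsilon^2)\,,
\]
so \eqref{eq:VI} gives $\sigma_\varphi(e_\varphi)\leq|m|=\Lambda(e_\varphi)$. The positive functional $\sigma_\varphi-\Lambda$ thus vanishes on $e_\varphi+1$. It then vanishes on every $f=O(e_\varphi+1)$, which is \eqref{eq:assoc}.

\medskip
\textbf{Step 3.} We prove the existence part of (2). Fix a measured valuation $(\Omega,m,\nu)$. Add to $\Omega$ one point of mass $n$, and write functions on the enlarged space as pairs $(s,h)\in\R\times L^0(\Omega,m)$. Define
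\[
\cC=\bigl\{(s,h):0\leq s\leq M(\psi)^{1/n}\text{ and }0\leq h\leq\nu(e_\psi)\text{ for some }\psi\in\cP\bigr\}\,.
\]
Here we may always take $\sup_X\psi=0$. By (P3), $\cC$ is convex. We check the remaining hypotheses of Lemma~\ref{lma:num}.

\textbf{Step 3.1.} The set $\cC$ contains a positive element. Indeed, choose $f\geq0$ in $\cD$ with $\nu(f)>0$ a.e. For small $\varepsilon>0$, Lemma~\ref{lma:key} gives a $\theta$-psh function $\chi\leq\Phi-\varepsilon f$ with $M(\chi)>0$.

\textbf{Step 3.2.} The set $\cC$ is bounded in measure. We have $s^n\leq M(\Phi)$, so otherwise there would be $c>0$ and $\psi_j\in\cP$ with $\sup_X\psi_j=0$ and $m\{\nu(e_{\psi_j})>4^j\}\geq c$. The function $\eta=\sum_{j\geq1}2^{-j}\psi_j$ lies in $\cP$, and $e_\eta\geq2^{-j}e_{\psi_j}$. Hence $m\{\nu(e_\eta)>2^j\}\geq c$ for all $j$. This is impossible, since $\nu(e_\eta)$ is finite a.e.

\textbf{Step 3.3.} The set $\cC$ is closed. Let $(s_j,h_j)\in\cC$ converge a.e.\ to $(s,h)$, and let $\psi_j$ be corresponding potentials with $\sup_X\psi_j=0$. Put $w_k=(\sup_{j\geq k}\psi_j)^*\in\cP$. By (P2), and by Lemma~\ref{lma:cont}(3) applied to finite maxima,
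\[
M(w_k)\geq s^n\,,\qquad
\nu(e_{w_k})=\inf_{j\geq k}\nu(e_{\psi_j})\geq\inf_{j\geq k}h_j\,.
\]
If $s>0$, replace $w_k$ by $P_\theta[w_k]$. This changes neither $M(w_k)$ nor $\nu(e_{w_k})$, by (P4) and Lemma~\ref{lma:cont}(2). In either case $w_k$ is a decreasing sequence with $\sup_Xw_k=0$, so its limit $w$ lies in $\cP$. We have $M(w)\geq s^n$, by (P4) if $s>0$ and trivially if $s=0$. Moreover $\nu(e_w)\geq\sup_k\nu(e_{w_k})\geq h$. Thus $(s,h)\in\cC$.

\textbf{Step 3.4.} Let $(\hat s,\hat h)\in\cC$ be given by Lemma~\ref{lma:num}. Choose $\varphi\in\cP$ with $M(\varphi)^{1/n}\geq\hat s>0$ and $\nu(e_\varphi)\geq\hat h>0$. For $\psi\in\cP$, the inequality of that lemma for $g=(M(\psi)^{1/n},\nu(e_\psi))$ implies \eqref{eq:VI}. By Step~2, our measured valuation is associated with $\varphi$.

\medskip
\textbf{Step 4.} We finish the proof of (2). By Lemma~\ref{lma:cont}(2), the condition in Step~2 depends only on the $P$-class of $\varphi$. Conversely, suppose that $(\Omega,m,\nu)$ is associated with both $\varphi$ and $\psi$. Put $\rho=(M(\psi)/M(\varphi))^{1/n}$ and $r=\nu(e_\psi)/\nu(e_\varphi)$. Adding the two inequalities \eqref{eq:VI}, we get
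\[
n\bigl(\rho+\rho^{-1}-2\bigr)+\int_\Omega\bigl(r+r^{-1}-2\bigr)\dd m\leq0\,.
\]
Hence $\rho=1$, and $r=1$ a.e. The function $w=\max(\varphi,\psi)$ then satisfies $\nu(e_w)=\nu(e_\varphi)$, so \eqref{eq:VI} gives $M(w)\leq M(\varphi)=M(\psi)$. By (P2) the three masses agree, and $\varphi$ is $P$-equivalent to $\psi$.

\medskip
\textbf{Step 5.} We prove (3). Here $\Phi=P_\theta[\Phi]_\cI$. Note that being algebraic depends only on the equivalence class, since $\nu(f)=0$ means $m\{\nu(|f|)>0\}=0$. Let $(\Omega,m,\nu)$ be associated with $\varphi$.

Suppose that it is algebraic. The function $\psi=P_\theta[\varphi]_\cI$ satisfies $\varphi\leq\psi\leq\Phi$ and $\nu(e_\psi)=\nu(e_\varphi)$. By \eqref{eq:VI} and (P2), $M(\psi)=M(\varphi)$. So $\varphi$ is $\cI$-good.

For the converse, given a quasi-psh function $u$, put $u^\natural=P_\omega[u]_\cI$ for a large K\"ahler form $\omega$. This function is $\cI$-good and $\cI$-equivalent to $u$, and these properties determine it up to $P$-equivalence. By (P7) and Lemma~\ref{lma:cont}(2), the map
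\begin{equation}\label{eq:natural}
\nu^\natural(u):=\nu(u^\natural)
\end{equation}
is well defined, additive and positively homogeneous, and it commutes with $\max$. It extends linearly to $\cD$. The extension still commutes with $\max$, because
\begin{equation}\label{eq:max}
\max(v-u,v'-u')=\max(v+u',v'+u)-u-u'\,.
\end{equation}
We have $\nu^\natural(u)\geq\nu(u)$, with equality when $u$ is $\cI$-good. So if $\varphi$ is $\cI$-good, then $\nu^\natural(e_\varphi)=\nu(e_\varphi)$, while $\nu^\natural(e_\psi)\leq\nu(e_\psi)$ for all $\psi\in\cP$. Hence \eqref{eq:VI} holds for the algebraic measured valuation $(\Omega,m,\nu^\natural)$. By Steps~1 and~2, it is equivalent to $(\Omega,m,\nu)$.
\end{proof}

The measured valuation of $\varphi$ can be read off from the level sets of $e_\varphi$. For $t>0$, define the positive measure
\[
\mu_t=\frac{n}{M(\varphi)}\,\mathbf 1_{\{e_\varphi=t\}}\,\theta_{\max(\varphi,\Phi-t)}\wedge\theta_\varphi^{n-1}\,.
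\]
If $\Phi=0$ and $\{\varphi=-t\}$ is a smooth regular level set, then $\mu_t$ is a constant multiple of the boundary measure $\mathrm d^{\mathrm c}\varphi\wedge\theta_\varphi^{n-1}$.

\begin{proposition}\label{prop:law}
Let $(\Omega,m,\nu)$ be associated with $\varphi$, and let $f_1,\dots,f_r\in\cD$. As $t\to\infty$, the image of $\mu_t$ under $(f_1,\dots,f_r)/t$ converges weakly to the image of $m$ under $(\nu(f_1),\dots,\nu(f_r))/\nu(e_\varphi)$.
\end{proposition}

\begin{proof}
Write $e=e_\varphi$, $e_t=\min(e,t)$ and $S=\theta_\varphi^{n-1}$. Since $e_t=\Phi-\max(\varphi,\Phi-t)$, plurifine locality gives
\[
-\ddc e_t\wedge S=\frac{M(\varphi)}{n}\mu_t+\rho_t\,,\qquad
\rho_t=\mathbf 1_{\{e<t\}}\theta_\varphi^n-\mathbf 1_{\{e\leq t\}}\theta_\Phi\wedge S\,.
\]
Let $f\in\cD$ satisfy $|f|\leq C(e+1)$. Let $g_t\in\cD$ be the truncation of $f$ at the levels $\pm(C(t+1)+1)$, so that $g_t=f$ on $\{e\leq t\}$. The integration by parts formula for bounded elements of $\cD$ \cite{Xia19,Lu21} states that
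\[
\int_Xg_t\,\ddc e_t\wedge S=\int_Xe_t\,\ddc g_t\wedge S\,.
\]
As $\int_X\ddc g_t\wedge S=0$, we may replace $e_t$ by $e_t-t$ on the right. Dividing by $-t$ and using locality again, we find
\[
\frac{M(\varphi)}{n}\int_X\frac ft\dd\mu_t+\int_X\frac ft\dd\rho_t
=\int_{\{e<t\}}\Bigl(1-\frac et\Bigr)\ddc f\wedge S\,.
\]
For $t\geq1$ we have $|f|/t\leq2C$ on $\{e\leq t\}$, and $|\rho_t|$ is bounded by a fixed non-pluripolar measure. Dominated convergence yields
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\int_X\frac ft\dd\mu_t=\sigma_\varphi(f)=\int_\Omega\frac{\nu(f)}{\nu(e)}\dd m\,.
\end{equation}
Taking $f=e$ shows that $|\mu_t|\to|m|$.

Now let $f\in\cD$ be arbitrary, let $a<b$, and put $h(x)=\max(a,\min(x,b))$. Applied to $\max(ae,\min(f,be))$, formula \eqref{eq:limit} gives $\int h(f/t)\dd\mu_t\to\int h(\nu(f)/\nu(e))\dd m$. Such functions $h$ and the constants span a space containing all compactly supported continuous piecewise linear functions. This proves the case $r=1$. The general case follows by the Cram\'er--Wold theorem.
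\end{proof}

For quasi-psh functions $u,v$, write $u\preceq_Pv$ if $\max(u,v)$ is $P$-equivalent to $v$. The next corollary is the counterpart for non-pluripolar masses of the valuative criterion for multiplier ideals in \cite{BFJ08}.

\begin{corollary}\label{cor:val}
We have $u\preceq_Pv$ if and only if $\nu(u)\leq\nu(v)$ for every measured valuation. In particular, if $\omega$ is a K\"ahler form, then $u\in\PSH(X,\omega)$ satisfies $\int_X\omega_u^n=\int_X\omega^n$ if and only if $\nu(u)=0$ for every measured valuation.
\end{corollary}

\begin{proof}
Necessity follows from Lemma~\ref{lma:cont}(2). For sufficiency, take for $\theta$ a large K\"ahler form, and put $\Phi=P_\theta[\max(u,v)]$ and $\varphi=v-\sup_Xv$. Every measured valuation vanishes on $e_\varphi$, so the one associated with $\varphi$ has $m=0$. It is also associated with $\Phi$. By Theorem~\ref{thm:class}(2), $\varphi$ and $\Phi$ are $P$-equivalent.
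\end{proof}

\begin{corollary}\label{cor:CY}
Let $\mu$ be a probability measure on $X$ that puts no mass on pluripolar sets, and let $(\Omega,m,\nu)$ be a measured valuation. There is a unique $\varphi\in\PSH(X,\theta)$ of positive mass with $\sup_X\varphi=0$ that satisfies $\theta_\varphi^n=M(\varphi)\mu$ and is associated with $(\Omega,m,\nu)$ for $\Phi=V_\theta$. Every normalized $\theta$-psh function of positive mass arises in this way.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:class} determines the $P$-class of $\varphi$. By \cite[Theorem~A]{DDL21a}, a $P$-class of positive mass contains exactly one normalized solution of $\theta_\varphi^n=M(\varphi)\mu$.
\end{proof}

We also record the analogue for $P$-classes of the last corollary of \cite{Xia22}.

\begin{corollary}
Let $X$ be projective of dimension $n\geq2$, let $\mathfrak d$ be a base-point free linear system, and let $u,v$ be quasi-psh. For $H\in\mathfrak d$ outside a pluripolar set, the following hold on each component of $H$. If $u\preceq_Pv$, then $u|_H\preceq_Pv|_H$. If $u$ is $\cI$-good, then so is $u|_H$.
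\end{corollary}

\begin{proof}
By \cite{Xia22}, quasi-every $H$ is smooth, and any given quasi-psh function restricts to a quasi-psh function on quasi-every $H$. If $u\preceq_Pv$, Lemma~\ref{lma:cont}(1) gives a quasi-psh $\eta$ with $u+2^{-j}\eta\leq v+C_j$ for all $j$. Restrict this inequality to $H$ and apply Corollary~\ref{cor:val}.

If $u$ is $\cI$-good, then (P7) and Lemma~\ref{lma:cont}(1) give $u_j+2^{-j}\eta-C_j\leq u\leq u_j$, where the $u_j$ have analytic singularities. Let $\nu$ be a measured valuation on a component of $H$, and define $\nu^\natural$ by \eqref{eq:natural}. Since $u_j|_H$ is $\cI$-good,
\[
\nu(u|_H)=\lim_j\nu(u_j|_H)=\lim_j\nu^\natural(u_j|_H)=\nu^\natural(u|_H)\,.
\]
By Corollary~\ref{cor:val}, $u|_H$ is $P$-equivalent to $(u|_H)^\natural$.
\end{proof}

On a curve, the non-algebraic measured valuations come from diffuse polar measures. In dimension two, a single atom can already be non-algebraic. The function in the next proposition is an isolated singularity of the kind first found by Li--Xia \cite{LX26}. The new point is the valuation that detects it.

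\begin{proposition}\label{prop:exotic}
If $n=2$, there are a linear map $\nu\colon\cD\to\R$ commuting with $\max$, with $\nu(1)=0$, and a quasi-psh function $\varphi$ with $\cI(k\varphi)=\mathcal O_X$ for all $k>0$, such that $\nu(\varphi)<0$.
\end{proposition}

\begin{proof}
Take coordinates $(z,w)$ near the closure of a unit bidisc $D\subseteq X$, and let $D'=\frac1{10}D$. For positive numbers $\varepsilon_j$ to be chosen, put
\[
p_0=w\,,\qquad p_{j+1}=p_j^2+\varepsilon_jz\,,\qquad
F_j=\max\bigl(|p_j|^{2^{-j}},|z|\bigr)\,,\qquad\varphi_j=\log F_j\,.
\]
On $\overline D$ we have $|F_{j+1}-F_j|\leq\delta_j:=\varepsilon_j^{2^{-j-1}}$. We will take $\sum_j\delta_j\leq1/10$. With $A=\log(10/9)$, we then have $\varphi_j+A\geq0$ on $\partial D$ and $\varphi_j+A\leq-1$ on $D'$. The only pole of $\varphi_j$ is the origin, and $(\ddc\varphi_j)^2=0$ elsewhere.

\textbf{Step 1.} Fix $j\geq1$. We have $p_j=w^{2^j}+zq_j$ with $q_j(0)=\varepsilon_{j-1}\neq0$. So $(p_j,w)$ are coordinates at $0$, and near $0$,
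\[
\varphi_j=\max\bigl(2^{-j}\log|p_j|,\,2^j\log|w|\bigr)+O(1)\,.
\]
Let $K_j(t)$ be the polydisc $\{|p_j|\leq\exp(-2^jt),\ |w|\leq\exp(-2^{-j}t)\}$ in these coordinates. There is $C_j\geq1$ such that, for all large $t$,
\[
\overline D\cap\{\varphi_j\leq-t-C_j\}\subseteq K_j(t)\subseteq\{\varphi_j\leq-t+C_j\}\,.
\]
Let $\psi\leq0$ be psh near $\overline D$, and put $N=-\sup_{D'}\psi$ and $s(t)=\sup_{K_j(t)}\psi$. The maximum principle gives $\psi\leq-s(t)(\varphi_j+A)/(t+C_j)$ on $D\cap\{\varphi_j>-t-C_j\}$, while $\psi\leq s(t)$ on the rest of $D$. Hence, for large $t$ independent of $\psi$,
\begin{equation}\label{eq:finite}
0\leq-s(t)\leq(t+C_j)N\leq2tN\,.
\end{equation}
Let $a(t)$ be the mean of $\psi$ over the distinguished boundary of $K_j(t)$. The Poisson kernel of $K_j(t)$ is at least $1/5$ at points of $K_j(t+2^j)$, and $s$ is convex. Therefore
\begin{equation}\label{eq:harnack}
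0\leq s(t)-a(t)\leq5\bigl(s(t)-s(t+2^j)\bigr)\leq5\cdot2^j\,\frac{s(t/2)-s(t)}{t/2}\leq20\cdot2^jN\,.
\end{equation}

\textbf{Step 2.} We make the choices inductively. Once $p_j$ is defined, take $t_j\geq j(2^j+C_j)$ so large that Step~1 applies and $K_j(t_j)\subseteq\frac1jD$. Since $p_j(z,0)$ has a simple zero at $0$, we can also take $0<z_j<1/j$ with $F_j(z_j,0)\geq2z_j^{2^{1-j}}$. We require the later choices to satisfy
\[
\sum_{i\geq j}\delta_i\leq\min\bigl(\exp(-t_j),\,z_j^{2^{1-j}}\bigr)\,.
\]

Fix a non-principal ultrafilter $\mathcal U$ on the positive integers. For quasi-psh $u$ on $X$, define
\[
\nu(u)=\lim_{\mathcal U}\,t_j^{-1}\sup_{K_j(t_j)}u\,.
\]
Near $\overline D$, the function $u$ differs from a negative psh function by a bounded function. So $\nu(u)$ is finite by \eqref{eq:finite}. By \eqref{eq:harnack}, the supremum may be replaced by the mean, so $\nu$ is additive. It is also positively homogeneous, kills constants and commutes with $\max$. By \eqref{eq:max}, its linear extension to $\cD$ commutes with $\max$ too.

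The function $\varphi=\log\lim_jF_j$ is psh on $D$, and it is finite and continuous off the origin. Its germ at $0$ therefore extends, by gluing with a maximum, to a quasi-psh function on $X$ that is locally bounded off $0$. Since $\varphi(z_j,0)\geq2^{1-j}\log z_j$, its Lelong number at $0$ vanishes, and all $\cI(k\varphi)$ are trivial by Skoda's theorem. On the other hand, $\varphi\leq-t_j+C_j+1$ on $K_j(t_j)$, so $\nu(\varphi)\leq-1$.
\end{proof}

\end{document}
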